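\documentclass[11pt]{article}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\W}{\mathcal W}
\newcommand{\Nm}{\mathcal N}
\newcommand{\En}{\mathcal E}
\newcommand{\Dr}{\mathcal D}
\newcommand{\Lap}{\overline\Delta}
\newcommand{\dd}{\overline d}
\DeclareMathOperator{\cg}{cong}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks[1]
\title{The Optimal Gap in Graphical Two-Choice Allocation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
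Balls arrive on uniformly random edges of a graph, and each must be given
permanently to one endpoint. We determine how small the difference between
the largest and smallest loads can be kept over an unbounded time horizon.
On the $n$-cycle the optimal expected gap is $\Theta(\log^{3/2}n)$; it was
known to lie between orders $\log n$ and $\log^2n$. On every simple
$d$-regular graph with edge connectivity $\kappa$ we give an online strategy
with gap $O((d/\kappa)\log^{3/2}(2n/d)+\log n)$, improving
$O((d/\kappa)\log^3n\log\log n)$. Rings of cliques show that this is the
correct worst-case order throughout the range of the three parameters. For
irregular graphs with degree-proportional capacities we obtain
$O((\dd/\kappa)\log^{3/2}n)$, where $\dd$ is the average degree. The
strategies minimize a norm defined by a weighted $p$-Laplace problem, with
$p$ of order $\log n$. The $\log^{3/2}$ lower bound adapts the construction
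behind the Leighton--Shor matching theorem, and holds even for fractional
allocations that know all requests in advance. It gives negative answers to
the three open questions of Okechukwu on this problem.
\end{abstract}

\section{Introduction}

The vertices of a connected graph $G$ are bins. In each step an edge is drawn
uniformly at random, and a new ball is put into one of its two ends, where it
stays. A strategy may inspect all loads before it decides. Its cost is the
expected difference between the largest and the smallest load, taken at the
worst time. We write $\OPT(G)$ for the least cost of an online strategy and
ask for its order of magnitude, in particular on the cycle.

On the complete graph this is the two-choice process of Azar, Broder, Karlin
and Upfal~\cite{ABKU99}. The graphical version is due to Kenthapadi and
Panigrahy~\cite{KP06}. Peres, Talwar and Wieder~\cite{PTW15} showed that the
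greedy rule has gap $O(\log n)$ on expanders. On the cycle, greedy and all
other monotone rules that read only the two offered loads eventually have gap
$\Omega(\sqrt n)$~\cite{Oke26a}. Bansal and Feldheim~\cite{BF22} showed that
global information removes this obstacle. For $d$-regular graphs with edge
connectivity $\kappa$ they proved the upper bound
$O((d/\kappa)\log^4n\log\log n)$ and the lower bound
$\Omega(d/\kappa+\log n)$.

The closest earlier work is that of Okechukwu~\cite{Oke26b}. It proves the
upper bounds $O((d/\kappa)\log^3n\log\log n)$ for regular graphs,
$O(\log^2n)$ for cycles, and $O(\dd\log^2n)$ for connected graphs of average
degree $\dd$ with degree-proportional capacities. It also introduces a cut
workload $\W$ with $\OPT\ge\W/6$, and constructs rings of cliques with gap
$\Omega((d/\kappa)\log n)$. Three questions are left open there: whether
$\OPT(C_n)=\Theta(\log n)$, whether $\OPT=O(\W)$ for equal or
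offer-proportional capacities, and whether $O((d/\kappa)\log n)$ is
attainable on all regular graphs.

We improve each of these upper bounds and answer all three questions in the
negative. For the cycle we prove
\begin{equation}\label{eq:intro-cycle}
 \OPT(C_n)=\Theta(\log^{3/2}n).
\end{equation}
Theorem~\ref{thm:general} gives $\OPT(G)=O((\dd/\kappa)\log^{3/2}n)$ for every
connected graph, with an exponential tail at each fixed time. For simple
regular graphs, Theorem~\ref{thm:regular} sharpens this to
\begin{equation}\label{eq:intro-regular}
 \OPT(G)=O\!\left(\frac d\kappa\log^{3/2}\frac{2n}{d}+\log n\right).
\end{equation}
Theorem~\ref{thm:lower} supplies the lower bound in~\eqref{eq:intro-cycle}.
Corollary~\ref{cor:tight} shows that~\eqref{eq:intro-regular} is attained for
all $d\ge3$, all even $\kappa<d$, and all multiples $n\ge3(d+1)$ of $d+1$.

The exponent $3/2$ has a geometric explanation. An allocation on the cycle
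matches each arrival, a point in space-time, to a slot $(v,i)$, the $i$th
place in bin $v$. If the gap is $R$, the matching moves points by $O(1)$ in
space and $O(R)$ in time. After an area-preserving rescaling both distances
are $O(\sqrt R)$. Leighton and Shor~\cite{LS89} showed that matching random
planar points to a grid requires distance of order $\log^{3/4}n$, which
suggests $R\asymp\log^{3/2}n$. Our lower bound uses the multiscale curve of
Shor~\cite{Shor86}; see also~\cite[Chapter~4]{Tal21}. An additional averaging
step is needed because the gap is only assumed small in expectation at
deterministic times.

The Leighton--Shor upper bound sees all the points at once, so it does not
give a strategy. Our main contribution is Theorem~\ref{thm:norm}. It
constructs a norm, equivalent to the maximum norm, that random arrivals
increase slowly compared with the rate at which a bounded flow can decrease
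it. The norm of a load vector is the least weighted $L^p$ cost of a plan for
levelling it in the future. To estimate the effect of new noise, we absorb
it into the plan along the direction in which the cost is flattest. A
Jacobian identity shows that this direction varies slowly. The identity is a
weighted form of the quasiregularity of planar $p$-harmonic
gradients~\cite{BI87}. Equations of $p$-Laplace type have been used for
offline random matching with a fixed exponent~\cite{ATV24,AGGT26}, and the
asymptotics of a white-noise form of the Leighton--Shor problem are studied
in~\cite{COP26}.

To pass from cycles to general graphs, we view edge biases as flows, as
in~\cite{BF22}, and use tours, as in~\cite{Oke26b}. Averaging over the tours
of a spanning-tree packing takes the place of the routing hierarchy and loses
only a constant factor.

The strategy of Theorem~\ref{thm:general} runs in expected polynomial time
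(Proposition~\ref{prop:time}). It is much slower than those
of~\cite{BF22,Oke26b}, which use $O(\log n)$ operations per ball. We determine
the worst case for given $n,d,\kappa$, and not $\OPT(G)$ for each individual
graph.

\section{Model and edge flows}\label{sec:model}

\subsection{Loads, capacities, and conventions}

Let $G=(V,E)$ be a connected simple graph with $n\ge3$ vertices, $M$ edges,
edge connectivity $\kappa$, and average degree $\dd=2M/n$. Requests are
independent uniform edges. The load vector after $t$ requests is $L_t$, with
$L_0=0$. An online strategy may use the past and private randomness. With the
degree-proportional capacities $c_v=\deg(v)/\dd$, put
\[
 H_t=\max_v\frac{L_t(v)}{c_v}-\min_v\frac{L_t(v)}{c_v},
 \qquad \OPT(G)=\inf\,\sup_{t\ge0}\E H_t,
\]
where the infimum is over online strategies. On a regular graph $H_t$ is the
ordinary gap. The centered loads $x_t(v)=L_t(v)-t\deg(v)/(2M)$ satisfy
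$H_t\le2\max_v|x_t(v)|/c_v$. The letters $c$ and $C$ denote positive absolute
constants that may change from line to line. Logarithms are natural.

\subsection{Blocks and tours}

For $g\in\R^V$ with zero sum, let $\cg(g)$ be the least value of
$\max_{uv\in E}|b(u,v)|$ over antisymmetric flows $b$ with net inflow $g$.
This is a norm. By the max-flow min-cut theorem it equals
$\max_X|g(X)|/e(X,V\setminus X)$, where $e(\cdot,\cdot)$ counts edges.

Our strategies work in \emph{blocks} of $m$ requests. During a block a flow
$b$ with $|b|\le1$ is held fixed, and a ball on $uv$ goes to $v$ with
probability $(1+b(u,v))/2$. The balls of the block then land independently,
each at $v$ with probability at most $\deg(v)/M$. The expected change of
$x_t$ is $m/(2M)$ times the net inflow of $b$. Hence
\begin{equation}\label{eq:budget}
 \text{any $g$ with }\cg(g)\le\frac m{2M}
 \text{ can be made the expected change over a block.}
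\end{equation}

We will control loads on an auxiliary cycle of $N\ge3$ \emph{sites}. Let
$\R^N_0$ be the Euclidean space of vectors with zero sum. With cyclic
indices, put $(\partial u)_j=u_{j+1}-u_j$ and
\[
 \Dr=\{\partial u:\|u\|_\infty\le1\},\qquad
 \sigma(g)=\max_{f\in\Dr}\langle g,f\rangle=\sum_j|g_j-g_{j-1}|.
\]
Thus $\Dr$ is the set of drifts that a flow of size at most one can produce
on the cycle.

\begin{lemma}\label{lem:tours}
Place each of $N$ sites at some vertex of $G$. There are $\kappa$ cyclic
orders of the sites, with drift sets $\Dr^1,\ldots,\Dr^\kappa$, that have the
following property. Let $f^i\in\beta\Dr^i$, let $\bar f$ be the average of the
$f^i$, and let $g(v)$ be the sum of $\bar f$ over the sites at $v$. Then
$\cg(g)\le4\beta/\kappa$ and $\|g\|_\infty\le2\beta$.
\end{lemma}

\begin{proof}
Each order comes from a spanning tree. A $2\kappa$-edge-connected multigraph
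has $\kappa$ edge-disjoint spanning trees~\cite{NW61,Tutte61}. Doubling the
edges of $G$ therefore gives $\kappa$ spanning trees of $G$ that use each edge
at most twice. For each tree, list the sites in order of first visit by a
depth-first tour, keeping the sites at a vertex consecutive. The tour splits
into walks between consecutive sites, and it crosses each tree edge twice.
So $f^i$ can be routed in the $i$th tree with at most $2\beta$ on each edge.
Averaging gives the first bound. The second holds because a sum of
consecutive entries of $\partial u$ telescopes.
\end{proof}

\section{A norm with small Laplacian}\label{sec:norm}

Noise raises a convex potential at a rate given by its Laplacian. The best
drift in $\Dr$ lowers it at rate $\sigma$ of its gradient. The next theorem
compares the two rates. For a function $F$ on $\R^N_0$, let $\Lap F(x)$ be the
infimum of $\Delta\psi(x)$ over $C^2$ functions $\psi$ with $\psi\ge F$ near
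$x$ and $\psi(x)=F(x)$.

\begin{theorem}\label{thm:norm}
For every $N\ge3$ there is a norm $\Nm$ on $\R^N_0$, differentiable away from
zero, such that $c\|x\|_\infty\le\Nm(x)\le C\|x\|_\infty$ and
\begin{equation}\label{eq:norm}
 \Lap\Nm(x)\le C\log^{3/2}N\;\frac{\sigma(\nabla\Nm(x))}{\Nm(x)}
 \qquad(x\ne0).
\end{equation}
\end{theorem}

\subsection{Plans and their energy}

Put $p=4+\lceil\log N\rceil$ and $K=\sqrt{p-1}$. We often use that $N^{1/p}$
and $K^{1/p}$ are bounded. Let $\Omega=(\R/N\mathbb Z)\times(0,\infty)$, with
coordinates $(s,r)$. A \emph{plan} is a continuous function $h$ on
$\overline\Omega$ that lies in $W^{1,p}_{\rm loc}(\Omega)$ and has finite
energy
\[
 \En(h)=\int_\Omega r\,|\nabla h|^p.
\]
Its \emph{load vector} has coordinates $h(j+1,0)-h(j,0)$. One should think of
$r$ as future time, of $\partial_sh$ as the planned load, and of
$\partial_rh$ as the planned flow. Define
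\[
 \Phi(x)=\inf\{\En(h):h\text{ has load vector }x\},\qquad\Nm=\Phi^{1/p}.
\]

\begin{lemma}\label{lem:basic}
For every plan $h$ and all $a,a'\in\overline\Omega$ with $|a-a'|\le1$,
\begin{equation}\label{eq:morrey}
 |h(a)-h(a')|\le C|a-a'|^{1-3/p}\En(h)^{1/p}.
\end{equation}
The infimum defining $\Phi$ is attained. The function $\Nm$ is a norm with
$c\|x\|_\infty\le\Nm(x)\le C\|x\|_\infty$, and it is differentiable at every
$x\ne0$. Its gradient $g$ there satisfies
\begin{equation}\label{eq:gradient}
 c/N\le\sigma(g)\le C,\qquad\|g\|_2^2\le C\sigma(g).
\end{equation}
\end{lemma}

\begin{proof}
We apply Morrey's inequality on squares that shrink toward the boundary. On a
square $Q$ of side $\ell\le1$, the oscillation of $h$ is at most
$C\ell^{1-2/p}\|\nabla h\|_{L^p(Q)}$. The constant is absolute, by the case
$p=4$ and H\"older's inequality. If $Q\subseteq\{r\ge\ell\}$, the bound is at
most $C\ell^{1-3/p}\En(h)^{1/p}$. Take $\ell=|a-a'|$. Join each of $a,a'$ to
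its translate by $(0,\ell)$ using such squares of sides
$\ell/2,\ell/4,\ldots$, and join the two translates by one square of side
$\ell$. Since $1-3/p\ge1/4$, summing gives~\eqref{eq:morrey}.

It follows that $\|x\|_\infty\le C\Nm(x)$. It also follows that a minimizing
sequence with $h(0,0)=0$ has a locally uniformly convergent subsequence. The
limit is a minimizer by weak lower semicontinuity. For the upper bound, let
$F_x$ be the piecewise linear function with $F_x(0)=0$ and increments $x_j$.
The plan $F_x(s)(1-r/N)_+$ has energy at most $2^pN^3\|x\|_\infty^p$.
Homogeneity and the triangle inequality for $\Nm$ come from those of
$\En^{1/p}$.

Let $h$ be a minimizer for $x$. Let $y\mapsto h_y$ be any linear map such that
$h_y$ is a plan with load vector $y$; we have just given one. Then
\begin{equation}\label{eq:majorant}
 \Psi(y)=\En(h+h_y)\quad\text{is $C^2$,}\qquad
 \Psi(y)\ge\Phi(x+y),\qquad\Psi(0)=\Phi(x).
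\end{equation}
A convex function is differentiable wherever a differentiable function
touches it from above. So $\Phi$ is differentiable.

Finally, $\langle g,y\rangle\le\Nm(y)\le C\|y\|_\infty$ for all
$y\in\R^N_0$, which gives $\|g\|_1\le C$. As $g$ has zero sum,
$\|g\|_\infty\le\sigma(g)\le2\|g\|_1$. These bounds and
$\Nm(x)=\langle g,x\rangle\le N\|g\|_\infty\|x\|_\infty$
imply~\eqref{eq:gradient}.
\end{proof}

For the rest of the section fix $x\ne0$ and a minimizer $h$. Write
\[
 \rho=|\nabla h|,\qquad\sigma=\sigma(\nabla\Nm(x)),\qquad
 \mu(r)=\min\{Kr,\,1,\,(KN/r)^2\}.
\]
The weight $\mu$ satisfies $|r\mu'|\le2\mu$ and $\int_\Omega\mu\le2KN^2$.

\begin{lemma}\label{lem:shift}
We have $\displaystyle\int_\Omega\mu\rho^{p-2}\le Cp\,\sigma\,\Nm(x)^{p-2}$.
\end{lemma}

\begin{proof}
Following the plan for a short time lowers its energy, and convexity turns
this into a bound on the gradient. Put $\delta=1/K$. The plan $h(s,r+\delta)$
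has load vector $x+\partial u$, where $u_j=h(j,\delta)-h(j,0)$.
By~\eqref{eq:morrey}, $\|u\|_\infty\le C\delta\Nm(x)$. Its energy is
\[
 \int_\Omega(r-\delta)_+\rho^p
 =\Phi(x)-\int_\Omega\min\{r,\delta\}\rho^p
 \le\Phi(x)-\delta\int_\Omega\mu\rho^p.
\]
On the other hand, convexity gives
$\Phi(x+\partial u)\ge\Phi(x)-p\Nm(x)^{p-1}\sigma\|u\|_\infty$. Hence
$\int\mu\rho^p\le Cp\,\sigma\Nm(x)^p$. H\"older's inequality now yields
\[
 \int_\Omega\mu\rho^{p-2}
 \le(2KN^2)^{2/p}(Cp\,\sigma)^{1-2/p}\Nm(x)^{p-2},
\]
and $\sigma^{-2/p}\le C$ by~\eqref{eq:gradient}.
\end{proof}

\subsection{The direction of an optimal plan}

The minimizer is a weak solution of
$\operatorname{div}(r|\nabla h|^{p-2}\nabla h)=0$ in $\Omega$. Such solutions
have locally H\"older continuous gradient~\cite{DiB83,Tol84}. By Schauder
theory they are then smooth on the open set $\Omega_+=\{\rho>0\}$. We use only
these qualitative facts, and none of the associated constants.

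On $\Omega_+$ write
\[
 \nabla h=\rho\nu,\qquad\nu=(\cos\alpha,\sin\alpha),\qquad
 \tau=(-\sin\alpha,\cos\alpha),\qquad\ell=\log\rho.
\]
The angle $\alpha$ is defined modulo $2\pi$, so $\nabla\alpha$ is well
defined. Subscripts denote directional derivatives. The equation
$\operatorname{curl}\nabla h=0$ and the Euler--Lagrange equation become
\begin{equation}\label{eq:system}
 \ell_\tau=\alpha_\nu,\qquad
 K^2\ell_\nu+\alpha_\tau+\frac{\sin\alpha}r=0.
\end{equation}
For a real or complex vector $v$ put
\[
 B(v)=K^2|v\cdot\nu|^2+|v\cdot\tau|^2,\qquad
 b=K^2\sin^2\alpha+\cos^2\alpha,\qquad
 \Gamma=\frac{r^2K^2}b\,B(\nabla\alpha).
\]
The Hessian of $|\cdot|^p$ at $\nabla h$ is the form $p\rho^{p-2}B$. The
quantity $\Gamma$ measures how fast its axes turn. We use the cutoffs
$\chi_m(t)=\min\{1,(m-|\log t|)_+\}$. They are compactly supported in
$(0,\infty)$, increase to one with $m$, and satisfy $|t\chi_m'(t)|\le1$.

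\begin{lemma}\label{lem:direction}
We have $\displaystyle\int_{\Omega_+}\mu\rho^{p-2}\,\Gamma
\le100\int_\Omega\mu\rho^{p-2}$.
\end{lemma}

\begin{proof}
Up to a lower-order term, $B(\nabla\alpha)$ is a Jacobian, and integrating a
Jacobian by parts gains a factor $p-2$. Let
$J=\ell_s\alpha_r-\ell_r\alpha_s=\ell_\nu\alpha_\tau-\ell_\tau\alpha_\nu$.
By~\eqref{eq:system},
\begin{equation}\label{eq:jacobian}
 B(\nabla\alpha)=-K^2J-\frac{\alpha_\tau\sin\alpha}r.
\end{equation}
Put $k=K^2/b$, which is a function of $\alpha$ alone. For $\varepsilon>0$ let
$\phi=(\rho^{p-2}-\varepsilon)_+$ and $\Omega_\varepsilon=\{\phi>0\}$. Since
$\partial_s(k\alpha_r)=\partial_r(k\alpha_s)$, almost everywhere we have
\[
 \partial_s(\phi k\alpha_r)-\partial_r(\phi k\alpha_s)
 =(p-2)\rho^{p-2}kJ\,\mathbf 1_{\Omega_\varepsilon}.
\]
Multiply by $\eta(r)=r^2\mu(r)\chi_m(r)^2$ and integrate by parts. There are
no boundary terms, because $\eta\phi$ is Lipschitz with compact support in
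$\Omega_+$. With~\eqref{eq:jacobian} this gives
\[
 I:=\int_{\Omega_\varepsilon}\mu\chi_m^2\rho^{p-2}\,\Gamma
 =-\frac{K^2}{p-2}\int_{\Omega_\varepsilon}\eta'\phi\,k\alpha_s
  -\int_{\Omega_\varepsilon}\frac\eta r\rho^{p-2}k\alpha_\tau\sin\alpha.
\]
Now $\alpha_s=\alpha_\nu\cos\alpha-\alpha_\tau\sin\alpha$, and
Cauchy--Schwarz gives
\[
 k\bigl(|\alpha_\nu\cos\alpha|+|\alpha_\tau\sin\alpha|\bigr)
 \le k\sqrt{B(\nabla\alpha)}\,\frac{\sqrt b}K=\frac{\sqrt\Gamma}r.
\]
Also $|\eta'|\le6r\mu\chi_m$ and $K^2/(p-2)\le3/2$. Therefore
\[
 I\le10\int_{\Omega_\varepsilon}\mu\chi_m\rho^{p-2}\sqrt\Gamma
  \le10\sqrt I\left(\int_\Omega\mu\rho^{p-2}\right)^{1/2}.
\]
As $I$ is finite, $I\le100\int\mu\rho^{p-2}$. Let $\varepsilon\downarrow0$ and
$m\to\infty$.
\end{proof}

\subsection{Absorbing the noise}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Only~\eqref{eq:norm} remains. We extend each perturbation of $x$ harmonically,
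in a complex coordinate adapted to the form $B$.

Let $w:\overline\Omega\to\mathbb C/N\mathbb Z$ be Lipschitz, with $w(s,0)=s$
and $r/K\le\im w\le Kr$. For $\omega=2\pi l/N$ with $1\le l\le N/2$, the real
and imaginary parts of
\[
 \sqrt{2/N}\;\frac{e^{i\omega w}}{e^{i\omega}-1}
\]
are plans. Their load vectors are the real and imaginary parts of
$(\sqrt{2/N}\,e^{i\omega j})_j$. These vectors form an orthonormal basis of
$\R^N_0$, except that for $\omega=\pi$ we keep only the real part and divide
it by $\sqrt2$. Use these plans to define $h_y$ in~\eqref{eq:majorant}. Since
$\omega/|e^{i\omega}-1|\le\pi/2$, summing second derivatives over the basis
gives
\[
 \Lap\Phi(x)\le\Delta\Psi(0)
 \le p\int_{\Omega_+}r\rho^{p-2}\varphi(\im w)B(\nabla w),\qquad
 \varphi(t)=\frac{\pi^2}{2N}\sum_{1\le l\le N/2}e^{-4\pi lt/N}.
\]
The geometric series satisfies $t\varphi(t)\le C\min\{t,1,(N/t)^2\}$, and for
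$t=\im w$ this is at most $C\mu(r)$. Hence
\begin{equation}\label{eq:trace}
 \Lap\Phi(x)\le Cp\int_{\Omega_+}\mu\rho^{p-2}\,\frac{rB(\nabla w)}{\im w}.
\end{equation}

The coordinate we would like to use is $w_*=s+r\zeta(\alpha)$, where
\[
 \zeta(\alpha)=\frac{\sin\alpha+iK\cos\alpha}{\cos\alpha-iK\sin\alpha}.
\]
The denominator has squared modulus $b$. Multiplying by it turns
$(1,\zeta)\cdot\nu$ into $1$ and $(1,\zeta)\cdot\tau$ into $iK$. Direct
calculation thus gives
\[
 B\bigl((1,\zeta)\bigr)=\frac{2K^2}b,\qquad
 \im\zeta=\frac Kb\in\Bigl[\frac1K,K\Bigr],\qquad
 |\zeta'|=\frac{K^2-1}b.
\]
Since $\nabla w_*=(1,\zeta)+r\zeta'\nabla\alpha$, we obtain
\begin{equation}\label{eq:ideal}
 \frac{rB(\nabla w_*)}{\im w_*}
 \le\frac bK\left(\frac{4K^2}b+\frac{2r^2K^4}{b^2}B(\nabla\alpha)\right)
 =K(4+2\Gamma).
\end{equation}

The function $w_*$ need not be Lipschitz, so we cut it off. Put
$\chi=\chi_m(r)\chi_m(\rho)$, which has compact support in $\Omega_+$, and let
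$w=\chi w_*+(1-\chi)(s+ir)$. This $w$ is admissible in~\eqref{eq:trace}, and
it satisfies~\eqref{eq:ideal} almost everywhere on $\{\chi=1\}$.
By~\eqref{eq:system},
\[
 r|\nabla\chi|\le1+r|\nabla\ell|\le2+r|\nabla\alpha|\le2+\sqrt\Gamma.
\]
So on all of $\Omega_+$ we have $rB(\nabla w)/\im w\le C_p(1+\Gamma)$, with a
constant depending only on $p$. The function $\mu\rho^{p-2}(1+\Gamma)$ is
integrable by Lemmas~\ref{lem:shift} and~\ref{lem:direction}. The sets
$\Omega_+\cap\{\chi<1\}$ decrease to the empty set as $m\to\infty$, so their
contribution to~\eqref{eq:trace} tends to zero. The two lemmas now give
\[
 \Lap\Phi(x)\le CpK\int_{\Omega_+}\mu\rho^{p-2}(1+\Gamma)
 \le Cp^2K\,\sigma\,\Nm(x)^{p-2}.
\]
Since $t\mapsto t^{1/p}$ is increasing and concave,
$\Lap\Nm(x)\le p^{-1}\Nm(x)^{1-p}\,\Lap\Phi(x)\le CpK\sigma/\Nm(x)$. Finally,
$pK\le C\log^{3/2}N$.
\end{proof}

\section{Exponential moments under a bounded drift}\label{sec:moments}

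Theorem~\ref{thm:norm} is an infinitesimal statement. We integrate it first
for Gaussian noise, and then compare a block of balls with a Gaussian vector.
Let $W_t$ be standard Brownian motion in $\R^N_0$.

\begin{lemma}\label{lem:gaussian}
Let $\lambda>0$ be a sufficiently small absolute constant and put
$U=\cosh(\lambda\Nm)$. There are $\gamma=c/N$ and $A=\exp(C\log^{3/2}N)$ such
that
\[
 v(t,x):=\E\min_{f\in t\Dr}U(x+W_t+f)\le e^{-\gamma t}U(x)+At
 \qquad(t\ge0,\ x\in\R^N_0).
\]
\end{lemma}

\begin{proof}
We prove a differential inequality and apply the usual comparison argument
for viscosity supersolutions~\cite{CIL92}. For $x\ne0$ choose $f(x)\in\Dr$
with $\langle\nabla\Nm(x),f(x)\rangle=-\sigma$, where
$\sigma=\sigma(\nabla\Nm(x))$. Put $f(0)=0$. We claim that
\begin{equation}\label{eq:super}
 \tfrac12\Lap U+\langle\nabla U,f\rangle\le-\gamma U+A.
\end{equation}
For $x\ne0$, \eqref{eq:norm} and~\eqref{eq:gradient} give
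\[
 \Lap U\le C\lambda\sigma\left(\frac{\log^{3/2}N}{\Nm}\sinh(\lambda\Nm)
       +\lambda\cosh(\lambda\Nm)\right),\qquad
 \langle\nabla U,f\rangle=-\lambda\sigma\sinh(\lambda\Nm).
\]
Take $\lambda$ small and then $R=C\log^{3/2}N$ with $C$ large. Where
$\Nm\ge R$, the left side of~\eqref{eq:super} is at most
$-\lambda\sigma U/4\le-\gamma U$. Where $0<\Nm<R$, it is at most
$Ce^{\lambda R}\log^{3/2}N$. Near zero $U\le1+C\|x\|_2^2$, so
$\Lap U(0)\le CN$. This proves~\eqref{eq:super}. We take $\lambda$ so small
that $U_2=\cosh(2\lambda\Nm)$ also satisfies~\eqref{eq:super}, with the same
$f$ and some constant $A_2$ in place of $A$.

For $\varepsilon>0$ put
$Y(t,x)=e^{-\gamma t}U(x)+At+\varepsilon\bigl(U_2(x)+(A_2+1)t\bigr)$. Then
\begin{equation}\label{eq:barrier}
 \tfrac12\Lap Y+\langle\nabla Y,f\rangle\le\partial_tY-\varepsilon.
\end{equation}
Suppose $v>Y$ somewhere in $[0,T]\times\R^N_0$. On this set $v$ is continuous
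and $v/U$ is bounded, while $U_2/U\to\infty$ at infinity. So $v-Y$ attains a
positive maximum at some $(t,x)$, and $t>0$ because $v(0,\cdot)=U$. For
$0<\delta<t$, the inclusion $\delta f(x)+(t-\delta)\Dr\subseteq t\Dr$ gives
$v(t,x)\le\E v(t-\delta,x+\delta f(x)+W_\delta)$. By maximality,
\[
 Y(t,x)\le\E Y(t-\delta,x+\delta f(x)+W_\delta).
\]
Bound $U$ and $U_2$ near $x$ by $C^2$ functions touching them from above, and
expand. Leaving that neighborhood contributes $o(\delta)$, since $Y$ grows
only exponentially. By~\eqref{eq:barrier}, the right side is at most
$Y(t,x)-\varepsilon\delta+o(\delta)$, a contradiction. Hence $v\le Y$, and we
let $\varepsilon\downarrow0$.
\end{proof}

\begin{proposition}\label{prop:control}
Let $N\ge3$ and $0<\beta\le\Lambda$, with $\Lambda\ge C_0\log(N\Lambda/\beta)$
for a large absolute constant $C_0$. Suppose that, conditionally on the
history before it, block $k$ produces independent random probability vectors
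$a_1,\ldots,a_m\in\R^N$ with $\|\sum_i\E a_i\|_\infty\le\Lambda$. Put
$\xi_k=\sum_i(a_i-\E a_i)$, with these conditional means. Starting from
$y_0=f_0=0$, define
\begin{equation}\label{eq:rule}
 y_k=y_{k-1}+\xi_k+f_k,\qquad
 \text{where $f_k\in\beta\Dr$ minimizes $\Nm(y_k)$.}
\end{equation}
Then
\[
 \sup_k\E\exp\!\left(\frac{c\beta}\Lambda\|y_k\|_\infty\right)
 \le\left(1+\frac{\beta^2}\Lambda\right)\exp(C\log^{3/2}N).
\]
\end{proposition}

\begin{proof}
Symmetrization replaces the block by a Gaussian vector with random variance.
Put $\theta=\beta/(16\pi\Lambda)$ and $t=\theta\beta=16\pi\Lambda\theta^2$.
Let $F(x)=\min_{f\in t\Dr}U(x+f)$. This function is convex,
$F(x+x')\le e^{\lambda\Nm(x')}F(x)$, and $U(\theta y_k)=F(x+\theta\xi_k)$ for
$x=\theta y_{k-1}$. Extend $F$ to $\R^N$ by orthogonal projection, and
condition on the history before block $k$.

Let $g_i$ be independent standard normal variables with signs $\epsilon_i$.
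The symmetrization inequality, and then Jensen's inequality with
$\E|g_i|=\sqrt{2/\pi}$, give
\[
 \E F(x+\theta\xi_k)\le\E F\Bigl(x+2\theta\sum_i\epsilon_ia_i\Bigr)
 \le\E F\Bigl(x+\sqrt{2\pi}\,\theta\sum_ig_ia_i\Bigr).
\]
Put $n_*=\|\sum_ia_i\|_\infty$. The matrix $\sum_ia_ia_i^{\mathsf T}$ has
nonnegative entries and row sums at most $n_*$, so its operator norm is at
most $n_*$. Given the $a_i$, the last Gaussian vector therefore has covariance
at most $t+J$ times the identity, where $J=2\pi\theta^2(n_*-8\Lambda)_+\le n_*$.
Adding an independent centered Gaussian only increases the mean of a convex
function. With $W$ independent of $J$, we get
\[
 \E F(x+\theta\xi_k)\le\E F(x+W_{t+J})\le v(t,x)\,\E e^{\lambda\Nm(W_J)}.
\]
For fixed $J$ and small $\lambda$, a union bound over coordinates gives
$\E e^{\lambda\Nm(W_J)}\le2Ne^J$. Each coordinate of $\sum_ia_i$ is a sum of
independent variables in $[0,1]$, so
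\begin{equation}\label{eq:counts}
 \E e^{2n_*}\le Ne^{(e^2-1)\Lambda}\le Ne^{7\Lambda}.
\end{equation}
Consequently
\[
 \E e^{\lambda\Nm(W_J)}\le1+2N\,\E[e^{n_*};\,n_*>8\Lambda]
 \le1+2N^2e^{-\Lambda}.
\]
The hypothesis on $\Lambda$ gives $t\ge(\beta/\Lambda)^2/(16\pi)$ and
$2N^2e^{-\Lambda}\le\min\{1,\gamma t/2\}$. By Lemma~\ref{lem:gaussian},
\begin{equation}\label{eq:recursion}
 \E U(\theta y_k)\le e^{-\gamma t/2}\,\E U(\theta y_{k-1})+2At.
\end{equation}
Hence $\E U(\theta y_k)\le1+2At+4A/\gamma$ for every $k$. The claim follows
from $\Nm\ge c\|\cdot\|_\infty$.
\end{proof}

\section{Allocation strategies}\label{sec:upper}

Both strategies below run~\eqref{eq:rule} separately for each of the $\kappa$
cyclic orders of Lemma~\ref{lem:tours}, with the same noise $\xi_k$. Write
$\bar y_k$ and $\bar f_k$ for the averages over the orders. Then
$\bar y_k=\bar y_{k-1}+\xi_k+\bar f_k$, and by convexity $\bar y_k$ obeys the
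bound of Proposition~\ref{prop:control}. The drift $\bar f_k$ is known at the
end of block $k$ and is delivered during block $k+1$.

\subsection{All connected graphs}

\begin{theorem}\label{thm:general}
Every connected simple graph on $n\ge3$ vertices, with degree-proportional
capacities, has an online strategy such that for all $t\ge0$ and $z\ge0$,
\[
 \Pr\left\{H_t>C\frac\dd\kappa\bigl(\log^{3/2}n+z\bigr)\right\}\le e^{-z}.
\]
In particular $\OPT(G)\le C(\dd/\kappa)\log^{3/2}n$.
\end{theorem}

\begin{proof}
We split vertices so that each site has noise and control of the same order.
Place $k_v=\lfloor\deg(v)/\kappa\rfloor\ge1$ sites at $v$, so that
$n\le N\le n^2$. Let $\mathsf S:\R^N\to\R^V$ add up the sites at each vertex.
A ball landing at $v$ produces the uniform probability vector on the sites
at $v$. For a large constant $C_1$ set
\[
 m=\lceil C_1(M/\kappa)\log n\rceil,\qquad
 \Lambda=\frac{2m\kappa}M,\qquad\beta=\frac\Lambda{16}.
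\]
Then $\Lambda=\Theta(\log n)$. Since $\deg(v)\le2\kappa k_v$, each site has
expected mass at most $\Lambda$ in a block, whatever the biases. So
Proposition~\ref{prop:control} applies.

Lemma~\ref{lem:tours} gives
$\cg(\mathsf S\bar f_k)\le4\beta/\kappa=m/(2M)$. By~\eqref{eq:budget}, we can
choose the biases in block $k+1$ so that the expected change of $x_t$ is
$\mathsf S\bar f_k$. This defines an online strategy. The actual change is
$\mathsf S(\bar f_k+\xi_{k+1})$, so by induction
\[
 x_{km}=\mathsf S(\bar y_k-\bar f_k).
\]
For $km\le t<(k+1)m$ we have $|x_t(v)-x_{km}(v)|\le k_v\max\{n_*,\Lambda\}$,
where $n_*$ is the largest site mass in block $k+1$. Since
$k_v/c_v\le\dd/\kappa$,
\[
 H_t\le\frac{2\dd}\kappa\bigl(\|\bar y_k\|_\infty+n_*+2\Lambda\bigr).
\]
Proposition~\ref{prop:control}, \eqref{eq:counts} and Cauchy--Schwarz give
$\E\exp(c\kappa H_t/\dd)\le\exp(C\log^{3/2}n)$. Apply Markov's inequality.
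\end{proof}

\subsection{Regular graphs of large degree}

When $d=n^{1-o(1)}$, the graph consists of $O(n/d)$ well-connected clusters
and a few other vertices. Only the cluster totals need the rule of
Section~\ref{sec:moments}.

\begin{theorem}\label{thm:regular}
Every connected simple $d$-regular graph on $n\ge3$ vertices has an online
strategy such that for all $t\ge0$ and $z\ge0$,
\[
 \Pr\left\{H_t>C\frac d\kappa\Bigl(\log^{3/2}\frac{2n}d+z\Bigr)
   +C\log n\right\}\le e^{-z}.
\]
In particular~\eqref{eq:intro-regular} holds.
\end{theorem}

\begin{proof}
We divide the noise into a part that is constant on clusters and a remainder
that is cheap to route. By Theorem~\ref{thm:general} we may assume that $n$ is
large and $d\ge n^{0.99}$.

\emph{Clusters.} We use the standard recursive splitting along sparse
cuts~\cite{KVV04}. Put $\phi=n^{0.9}$ and start with the single part $V$.
While some part $P$ has a subset $X$ with $|X|\le|P|/2$ and
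$e(X,P\setminus X)<\phi|X|$, split it. A vertex is on the smaller side at most
$\log_2n$ times, so at most $\phi n\log_2n$ edges are cut. Call a vertex
\emph{good} if more than half of its neighbors lie in its own part. At most
$4\phi n\log_2n/d\le d/4$ vertices are not good. A \emph{cluster} is a part
that contains a good vertex. Each cluster has more than $d/2$ vertices, and
each vertex of $G$ has at least $3d/4$ neighbors in the union of the
clusters. If $g$ is supported on this union and has zero sum on each cluster,
the cut condition within each cluster gives
\begin{equation}\label{eq:cluster}
 \cg(g)\le\|g\|_\infty/\phi.
\end{equation}

\emph{Sites.} For each cluster $P$, place $\lceil4|P|/d\rceil\le6|P|/d$ sites
at one good vertex of $P$. Then $3\le N\le6n/d$. We define three linear maps.
The map $\mathsf P$ spreads the mass at each vertex evenly over its neighbors
in the clusters; its entries are at most $4/(3d)$ and its row sums at most
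$4/3$. The map $\mathsf A$ applies $\mathsf P$ and then divides the mass of
each cluster evenly among its sites. The map $\mathsf S$ spreads the mass of
each site evenly over its cluster. Thus $\mathsf{SA}$ is $\mathsf P$ followed
by averaging on clusters, and $\|\mathsf Sy\|_\infty\le6\|y\|_\infty/d$.

A ball at $v$ produces the probability vector $\mathsf A\mathbf e_v$. Set
\[
 \Lambda_0=\lceil C_1\log n\rceil,\qquad m=n\Lambda_0,\qquad
 \Lambda=d\Lambda_0,\qquad\beta=\frac{\kappa\Lambda_0}{24d}.
\]
In a block, each vertex receives at most $2\Lambda_0$ balls in expectation,
and each site has expected mass at most $\Lambda$. Since $\beta^2\le\Lambda$,
Proposition~\ref{prop:control} gives
\begin{equation}\label{eq:coarse}
 \E\exp\bigl(c(\kappa/d)\|\mathsf S\bar y_k\|_\infty\bigr)
 \le\exp(C\log^{3/2}N).
\end{equation}

We route $\mathsf S\bar f_k$ in three steps. Lemma~\ref{lem:tours} delivers
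the total of each cluster, of size at most $2\beta$, to its chosen good vertex
with congestion at most $4\beta/\kappa$. Spreading this total over the
neighbors of that vertex in the cluster costs at most $4\beta/d$. Levelling it
over the cluster costs at most $4\beta/(d\phi)$, by~\eqref{eq:cluster}. Hence
$\cg(\mathsf S\bar f_k)\le12\beta/\kappa=\Lambda_0/(2d)$. This is half of the
budget $m/(2M)=\Lambda_0/d$ in~\eqref{eq:budget}.

\emph{The remainder.} Let $\eta_k\in\R^V$ be the vector of ball counts in
block $k$ minus its conditional mean. Then $\xi_k=\mathsf A\eta_k$. Put
$\eta'_k=\eta_k-\mathsf S\xi_k$. Routing $\eta_k-\mathsf P\eta_k$ along single
edges and the rest by~\eqref{eq:cluster} gives
\[
 d\cg(\eta'_k)\le3\|\eta_k\|_\infty+\frac{2d}\phi\|\mathsf P\eta_k\|_\infty
 \le\max_\psi\langle\psi,\eta_k\rangle.
\]
Here $\psi$ ranges over the $4n$ vectors $\pm6\mathbf e_v$ and
$\pm(4d/\phi)\mathsf P^{\mathsf T}\mathbf e_v$, all of Euclidean norm at most
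$6$. A random variable with $|Y|\le1$ satisfies $\E e^{Y-\E Y}\le e^{\E Y^2}$.
Apply this to each ball. For $s=1/288$, conditionally on the past, we get
$\E e^{s\langle\psi,\eta_k\rangle}\le e^{72s^2\Lambda_0}=e^{s\Lambda_0/4}$.
If $C_1$ is large, it follows that
\begin{equation}\label{eq:remainder}
 \E e^{sd\cg(\eta'_k)}\le4ne^{s\Lambda_0/4}\le\tfrac12e^{s\Lambda_0/2}.
\end{equation}
Let $y'_0=f'_0=0$ and $y'_k=y'_{k-1}+\eta'_k+f'_k$. Here $f'_k$ shrinks
$y'_{k-1}+\eta'_k$ toward zero, reducing its norm $\cg$ by $\Lambda_0/(2d)$,
or to zero if the norm is smaller than that. Then
\[
 d\cg(y'_k)\le\bigl(d\cg(y'_{k-1})+d\cg(\eta'_k)-\Lambda_0/2\bigr)_+.
\]
By~\eqref{eq:remainder} and induction, $\E e^{sd\cg(y'_k)}\le2$ for all $k$.
Note that $\|g\|_\infty\le d\cg(g)$ for every $g$ with zero sum.

\emph{The strategy.} In block $k+1$ use the drift $g_k=\mathsf S\bar f_k+f'_k$.
It satisfies $\cg(g_k)\le\Lambda_0/d$, so it is feasible and
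$\|g_k\|_\infty\le\Lambda_0$. By induction
$x_{km}=\mathsf S\bar y_k+y'_k-g_k$. During the next block a centered load
changes by at most $\Lambda_0$ plus the largest ball count. As
in~\eqref{eq:counts}, that count exceeds $C(\log n+z)$ with probability at
most $e^{-z}/3$. Combine this with~\eqref{eq:coarse} and the moment bound for
$y'_k$, using $\kappa\le d$.
\end{proof}

\subsection{Running time}

\begin{proposition}\label{prop:time}
The guarantee of Theorem~\ref{thm:general} can be achieved in expected time
polynomial in $n$ for each block.
\end{proposition}

\begin{proof}
We replace plans by piecewise linear functions on a fine grid. The trees of
Lemma~\ref{lem:tours} are found by matroid union, and the biases are then
explicit. So only the minimization in~\eqref{eq:rule} needs attention. With
the parameters of Theorem~\ref{thm:general}, an additive error $c/N$ in
$\Nm(y_k)$ multiplies the right side of~\eqref{eq:recursion} by at most
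$e^{\gamma t/4}$, which changes only constants. This also lets us round the
flows to a fixed grid of polynomial size. It thus suffices to achieve relative
error $\delta=c/(N(1+\|y_{k-1}+\xi_k\|_\infty))$ in time polynomial in
$N/\delta$. The expected time is then polynomial, by the exponential moment
bounds.

Let $h$ be a minimizer for $x$. Among the slabs $jN\le r\le(j+1)N$ with
$1\le j\le J$, one has energy at most $\Phi(x)/J$. Cut $h$ off to a constant
across this slab. By Poincar\'e's inequality this adds at most
$C^p\Phi(x)/J\le N^C\Phi(x)/J$ to the energy, and we take $J=N^C/\delta$.
Next, shift the plan by $2\varepsilon$ in $r$ and mollify it at scale
$\varepsilon=\delta^4$. The result is an average of translates, none of which
has larger energy. Its load vector changes by at most $C\delta\Nm(x)$,
by~\eqref{eq:morrey}, and its second derivatives are at most
$C\varepsilon^{-2}\Nm(x)$. Linear interpolation on a triangular grid of mesh
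$(\delta/N)^C$ therefore changes $\En^{1/p}$ by at most $\delta\Nm(x)$.

Consider piecewise linear plans $h'$ on this grid that are constant for
$r\ge(J+1)N$, and write $x(h')$ for the load vector. We have shown that the
minimum of $\En(h')^{1/p}+C\|x(h')-x\|_\infty$ is at most $(1+C\delta)\Nm(x)$.
It is at least $\Nm(x)$ by Lemma~\ref{lem:basic}. Minimizing jointly over $h'$
and $f_k$ is a convex program of polynomial size, which the ellipsoid
method~\cite{GLS88} solves to the required accuracy.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{A curve with many points below it}

We will inspect different parts of the graph at different times. The next
lemma selects these times. It is a version of the construction
in~\cite{Shor86,Tal21} that tolerates a vertical shift of the curve.

\begin{lemma}\label{lem:curve}
Let $N$ be sufficiently large, let $S\ge1$, and let $\Pi_1,\ldots,\Pi_N$ be
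independent Poisson processes of rate one. There is a random piecewise linear
function $\gamma$ on $[0,N]$, with $\gamma(0)=0$ and slopes in $[S/2,3S/2]$,
such that for every $s\in[0,S]$,
\begin{equation}\label{eq:curve}
 \E\sum_{j=1}^N\bigl(\Pi_j(\gamma(j)+s)-\gamma(j)-s\bigr)
 \ge c_0N\sqrt S\log^{3/4}N,
\end{equation}
where $c_0>0$ is an absolute constant.
\end{lemma}

\begin{proof}
At each scale the curve passes above a window if the window holds more points
than expected, and below it otherwise. Let $D=\lfloor\log_{64}N\rfloor\ge3$,
$a=S/(6\sqrt D)$, and $\ell_i=8^{2D-i}$ for $1\le i\le D$. Then
$a\ell_i/16\ge S$. Let $N'\ge N/2$ be the largest multiple of $\ell_1$ that is
at most $N$. At level $i$, divide $[0,N']$ into intervals of length $\ell_i$.

Start from $\gamma_0(x)=Sx$. The function $\gamma_{i-1}$ will be linear on each
interval $I$ of level $i$. Call $I$ \emph{active} if the slope there lies in
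$[3S/4,5S/4]$. The window of an active interval is
\[
 Q_I=\{(j,u):j\text{ is an integer in the middle half of }I,\
        |u-\gamma_{i-1}(j)|\le a\ell_i/16\}.
\]
We take the middle half to be half-open, so $Q_I$ has measure
$a\ell_i^2/16\ge1$. It lies in $\{u>0\}$. Let $\xi_I$ be the number of Poisson
points in $Q_I$ minus its measure. To obtain $\gamma_i$, add on each active
$I$ a tent with slopes $\pm a$ that vanishes at the ends of $I$. The tent
points up if $\xi_I>0$ and down otherwise. Put $\gamma=\gamma_D$. All slopes
stay in $[S/2,3S/2]$, since $a\le S/4$.

On the middle half of $I$ the tent has height at least $a\ell_i/4$. All later
tents together have height at most $a\ell_i/14$. The shift $s$ and the
half-height of every later window are at most $a\ell_i/16$. Since
$\frac14-\frac1{14}-\frac1{16}>\frac1{16}$, all later windows are disjoint
from $Q_I$. For the same reason, $Q_I$ lies entirely below $\gamma+s$ if
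$\xi_I>0$, and entirely above it otherwise.

Each window is thus chosen before it is inspected, and is disjoint from the
earlier ones. Given the earlier levels, $\xi_I$ is a centered Poisson
variable. Given all the windows and their contents, the remaining points are
still Poisson and contribute zero in expectation. So the left side
of~\eqref{eq:curve} equals $\E\sum_{I\text{ active}}(\xi_I)_+$. A centered
Poisson variable $\xi$ with variance $q\ge1$ has $\E\xi^4\le4q^2$. H\"older's
inequality gives $\E\xi_+=\frac12\E|\xi|\ge\sqrt q/4$. Each active interval of
level $i$ therefore contributes at least $\sqrt a\,\ell_i/16$.

The derivatives of distinct tents are orthogonal in $L^2$, so
$\int_0^{N'}(\gamma_i'-S)^2\le Da^2N'=S^2N'/36$. By Chebyshev's inequality, at
least $5/9$ of the intervals at each level are active. The total is at least
$cDN\sqrt a\ge cN\sqrt S\,D^{3/4}$.
\end{proof}

\subsection{Cycles and rings}

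A \emph{clairvoyant fractional allocation} splits each ball between the ends
of its edge, and may use the whole infinite request sequence to do so.
Assigned mass is never moved. Every online strategy is such an allocation.

\begin{theorem}\label{thm:lower}
Let $G$ be $d$-regular. Suppose that $V$ is divided into $N$ parts
$V_1,\ldots,V_N$ of equal size, with exactly $k\ge1$ edges between cyclically
consecutive parts and no other edges between different parts. If $N$ exceeds
an absolute constant, every clairvoyant fractional allocation satisfies
\[
 \limsup_{t\to\infty}\E\left[\max_vL_t(v)-\frac tn\right]
 \ge c\,\frac dk\log^{3/2}N.
\]
\end{theorem}

\begin{proof}
If the parts are inspected in increasing order of time, a ball can avoid being
counted only by crossing from $V_N$ to $V_1$. Let $E_j$ consist of the edges
inside $V_j$ and those from $V_j$ to $V_{j+1}$. By regularity $|E_j|=M/N$. Put
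$\varepsilon=kN/M\le1$. Fix $t_0$ and let
\[
 Y_t=\max_j\bigl(L_t(V_j)-t/N\bigr)\ge0,\qquad Y^*=\sup_{t\ge t_0}\E Y_t.
\]

Let the requests after $t_0$ arrive at the points of a Poisson process $\Pi$
of rate $N$, independent of the requests and the allocation. The requests in
the sets $E_j$ form independent Poisson processes $\Pi_j$ of rate one. Those
between $V_N$ and $V_1$ form a Poisson process $\Pi'$ of rate $\varepsilon$.
Write $\widehat Y(u)=Y_{t_0+\Pi(u)}$. By independence, $\E\widehat Y(u)\le Y^*$
for each $u\ge0$.

Let $0\le u_1\le\cdots\le u_N\le T$ be arbitrary, possibly random. A ball on
$E_j$ that arrives by time $u_j$ is split between $V_j$ and $V_{j+1}$. For
$j<N$, both portions are in place when their parts are inspected. Hence
\[
 \sum_jL_{t_0+\Pi(u_j)}(V_j)\ge t_0+\sum_j\Pi_j(u_j)-\Pi'(T).
\]
After centering, this gives
\begin{equation}\label{eq:inspection}
 \sum_j\widehat Y(u_j)\ge\sum_j\bigl(\Pi_j(u_j)-u_j\bigr)-\Pi'(T)
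   -\sup_{u\le T}|\Pi(u)-Nu|.
\end{equation}
Take $u_j=\gamma(j)+s$ from Lemma~\ref{lem:curve} and $T=2SN$, and average
over $s\in[0,S]$. Each time lies in at most two of the intervals
$[\gamma(j),\gamma(j)+S)$. So the average of the left side is at most
$(2/S)\int_0^T\widehat Y(u)\,du$, whose expectation is at most $4NY^*$. By
Doob's inequality, the last term in~\eqref{eq:inspection} has expectation at
most $2\sqrt{NT}\le3N\sqrt S$. Therefore
\[
 4Y^*\ge c_0\sqrt S\log^{3/4}N-2\varepsilon S-3\sqrt S.
\]
Choose $\sqrt S=c_0\log^{3/4}N/(8\varepsilon)$, which is at least one for large
$N$. Then $Y^*\ge c\,\varepsilon^{-1}\log^{3/2}N$. Finally,
$\max_vL_t(v)-t/n\ge Y_tN/n$ and $N/(n\varepsilon)=d/(2k)$. Since $t_0$ was
arbitrary, the theorem follows.
\end{proof}

\subsection{Matching bounds}

\begin{corollary}\label{cor:tight}
The following hold, with absolute implied constants.
\begin{enumerate}
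\item[(i)] For $n\ge3$, $\OPT(C_n)=\Theta(\log^{3/2}n)$. With
degree-proportional capacities, the same holds for the $n$-vertex path and for
the maximum of $\OPT$ over all $n$-vertex trees.
\item[(ii)] Let $d\ge3$, let $\kappa$ be even with $2\le\kappa<d$, and let
$n=N(d+1)$ for an integer $N\ge3$. Over simple $d$-regular graphs on $n$
vertices with edge connectivity $\kappa$,
\[
 \max_G\OPT(G)=\Theta\!\left(\frac d\kappa\log^{3/2}\frac{2n}d+\log n\right).
\]
\item[(iii)] The stochastic cut workload of~\cite{Oke26b} satisfies
$\OPT(C_n)\ge c\sqrt{\log n}\;\W(C_n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bounds are Theorems~\ref{thm:general} and~\ref{thm:regular}. For the
cycle, apply Theorem~\ref{thm:lower} with singleton parts; bounded $n$ is
covered by $H_1>0$. The bound for paths follows from
$\OPT(C_n)\le(1+1/n)\OPT(P_{n+1})$, which is~\cite[Corollary~4.7]{Oke26b}.

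For (ii), take $N$ copies of $K_{d+1}$ and delete a matching
$\{a_{j,i}b_{j,i}:i\le\kappa/2\}$ from the $j$th. Add the edges
$b_{j,i}a_{j+1,i}$, with $j$ taken cyclically. This graph is $d$-regular with
edge connectivity $\kappa$~\cite[Theorem~6.4]{Oke26b}.
Theorem~\ref{thm:lower} gives the first term when $N$ is large. The bound
$\OPT(G)=\Omega(d/\kappa+\log n)$ for all regular graphs~\cite{BF22} gives the
second term, and the first when $N$ is bounded.

Part (iii) follows from (i) and $\W(C_n)\le8\log(2n)+5$, which is a case
of~\cite[Proposition~6.2]{Oke26b}.
\end{proof}

The cycle is regular and strictly feasible in the sense of~\cite{Oke26b}, and
its capacities are both equal and offer-proportional. It is therefore a
counterexample for each of the three questions recalled in the introduction.

\section{Open problems}

Corollary~\ref{cor:tight} settles the worst case, but it does not characterize
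$\OPT(G)$ for a given graph. On cycles and rings of cliques, knowledge of the
future does not improve the $\log^{3/2}$ term by more than a constant factor.
Is the online optimum within a constant factor of the clairvoyant integral
optimum on every regular graph? Is $\OPT(G)=O(\sqrt{\log n}\,\W(G))$ on every
regular graph?

Our strategies solve a convex program in each block. We do not know whether
gap $O(\log^{3/2}n)$ on the cycle can be achieved with polylogarithmic work
per ball.

\end{document}
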